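\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\mcC{\mathcal{C}}
\def\mcH{\mathcal{H}}
\def\mcR{\mathcal{R}}
\def\mcT{\mathcal{T}}
\def\mcX{\mathcal{X}}
\def\mcY{\mathcal{Y}}
\def\USC{\mathcal{USC}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness on $\USC$'s without symmetry]{Uniqueness of self-similar Dirichlet forms on unconstrained Sierpinski carpets without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

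\begin{abstract}
We prove that every unconstrained Sierpinski carpet, the standard carpet included, carries only one irreducible, conservative, regular self-similar Dirichlet form, up to a constant factor. No symmetry of the form is assumed. Moreover, this form attracts every bounded quadratic form under renormalization. In particular, rescaled discrete energies converge to a multiple of it along the full sequence, even if only horizontal increments are counted.
\end{abstract}
\maketitle

\section{Introduction}
Unconstrained Sierpinski carpets ($\USC$'s), introduced by Cao and Qiu \cite{CQ1}, are planar carpets whose squares need not sit on a grid. Each of them carries a self-similar resistance form $(\E,\F)$ that is invariant under the dihedral group $D_4$. We call it the \emph{standard form} and write $r$ for its renormalization factor. By \cite[Theorem 1]{CQ2}, it is, up to a constant factor, the only self-similar $D_4$-symmetric resistance form with a continuous resistance metric.

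The other uniqueness theorems on carpets that we know also assume symmetry of the form. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} require invariance under all local isometries of a generalized Sierpinski carpet. On the standard carpet, Cao, Chen and Qiu \cite{CCQ} removed the rotations and settled the homogenization conjecture of \cite{BHHW}, but they keep the horizontal and vertical reflections and assume heat kernel estimates. Yang \cite{Y} proved uniqueness of self-similar $p$-energies on the standard carpet, again under $D_4$-symmetry. Our first goal is to show that no symmetry of the form is needed. Here $\mu$ is the normalized Hausdorff measure, and the remaining terms are defined in Section \ref{sec2}.

\begin{thm}\label{thm1}
Let $K$ be a $\USC$. Let $(\E',\F')$ be an irreducible, conservative, regular Dirichlet form on $L^2(K,\mu)$ that is self-similar with some factor $s>0$. Then $s=r$, $\F'=\F$ and $\E'=c\,\E$ for some $c>0$.

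In particular, every self-similar resistance form on $K$ with a continuous resistance metric is a multiple of $\E$, and hence is $D_4$-symmetric.
\end{thm}

The conclusion is false on the filled square, where $\int\nabla f\cdot A\nabla f\,dx$ is self-similar for every positive definite matrix $A$. It is also false on the Vicsek set \cite{M}. Accordingly, the proof uses both the holes of $K$ and the boundary segments of its cells.

Second, we show that $\E$ attracts all other quadratic forms, whether or not they are Markovian, local or positive. A quadratic form $B$ on $\F$ is \emph{bounded} if $|B(f)|\le C\E(f)$ for all $f$, and $\|B\|$ denotes the least such $C$.

\begin{thm}\label{thm2}
Let $K$ be a $\USC$. There are $\varphi^{(1)},\varphi^{(2)},\ldots\in\F$ with $\sum_j\E(\varphi^{(j)})=1$ such that, with $c(B)=\sum_jB(\varphi^{(j)})$,
\[
\lim_{n\to\infty}\ \sup_{\|B\|\le1}\Big|r^{-n}\sum_{w\in W_n}B(f\circ\Psi_w)-c(B)\,\E(f)\Big|=0\quad\text{for every }f\in\F.
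\]
\end{thm}

Let $q_1,q_2$ be the lower vertices of the unit square. Let $\mathcal D_n(f)$ be the discrete energy of \cite{KZ,CQ1}, that is, the sum of $(\int f\circ\Psi_w\,d\mu-\int f\circ\Psi_{w'}\,d\mu)^2$ over all pairs of intersecting cells of level $n$.

\begin{cor}\label{cor3}
There are $c_1,c_2>0$ such that, for every $f\in\F$,
\[
r^{-n}\sum_{w\in W_n}\big(f(\Psi_wq_2)-f(\Psi_wq_1)\big)^2\to c_1\E(f),\qquad r^{-n}\mathcal D_n(f)\to c_2\E(f).
\]
\end{cor}

As in \cite{BBKT}, we study the extreme ratios of two forms. If they differ, a blow-up argument in the spirit of Hino \cite{H} yields two nonconstant harmonic functions whose restrictions to any two cells of the same level are orthogonal. The main work is to exclude such a pair. This takes the place of the reflection arguments that earlier proofs apply to the unknown form; we only use the symmetry of $\E$. The argument is planar and linear. It does not cover higher dimensions, $p\ne2$, or unequal weights on the cells, and we do not know whether ``irreducible'' can be weakened to ``nonzero'' in Theorem \ref{thm1}.

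The paper is arranged as follows.

First, Section \ref{sec2} collects facts about $K$ and $\E$, and Section \ref{sec3} shows that a form as in Theorem \ref{thm1} is comparable to $\E$.

Then, Sections \ref{sec4} and \ref{sec5} treat harmonic functions near a hole. The former gives conditions under which no current passes between neighbouring cells along the hole. The latter shows, by planar duality, that the function is then constant along the hole.

Finally, Section \ref{sec6} excludes orthogonal pairs, and Section \ref{sec7} proves the three results above.

\section{The carpets and the standard form}\label{sec2}
Let $\square=[0,1]^2$ have vertices $q_1=(0,0)$, $q_2=(1,0)$, $q_3=(1,1)$, $q_4=(0,1)$, and let $L_1,L_2,L_3,L_4$ be its bottom, right, top and left sides. Its isometry group $\mathscr G\cong D_4$ contains
\[
\Gamma_h(x)=(1-x_1,x_2),\qquad\Gamma_v(x)=(x_1,1-x_2),\qquad\Gamma_d(x)=(x_2,x_1).
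\]

\begin{definition}[\cite{CQ1}]
Let $k\ge3$ and $N<k^2$ be integers, and let $\Psi_i(x)=x/k+c_i$ for $1\le i\le N$. Suppose that the squares $\Psi_i\square$ have disjoint interiors, and that their union is a connected $\mathscr G$-invariant subset of $\square$ containing $L_1$. The attractor $K=\bigcup_i\Psi_iK$ is called a $\USC$.
\end{definition}

\noindent\textbf{Basic settings and notations.}

(a). $W_n$ is the set of words of length $n$ in $\{1,\dots,N\}$, and $\Psi_w=\Psi_{w_1}\circ\dots\circ\Psi_{w_n}$. We call $K_w=\Psi_wK$ a \emph{cell} of level $n$, and $\Psi_wL_j$ its \emph{sides}. We write
\[
f_w=f\circ\Psi_w,\qquad x_w=\Psi_wq_1,\qquad V_n(f)=\sum_{w\in W_n}(\osc f_w)^2 .
\]
Sequences of functions carry superscripts.

(b). $\partial_0K=\bigcup_jL_j$, $\partial_nK=\bigcup_{w\in W_n}\Psi_w\partial_0K$, and $W_{n,j}=\{w\in W_n:K_w\cap L_j\ne\emptyset\}$. The cells of $W_{n,j}$ form a full row or column of $k^n$ cells along $L_j$.

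(c). Constants $C,c>0$ may depend on $K$ and on the forms under consideration.
\vspace{0.2cm}

Distinct cells of one level meet only along their sides, each meets a bounded number of others, and $\mathscr G$ permutes them. We take three more facts from \cite[(A3), Proposition 2.4, Lemma 5.1]{CQ2}. There is $c_0\in(0,1)$ such that two cells of level $n$ at distance less than $c_0k^{-n}$ both meet some cell of level $n$. The set $K\setminus\partial_0K$ is connected, and it is clearly dense. The space $K$ is locally path connected.

The bounded components of $\mathbb R^2\setminus K$ are called \emph{holes}. They are the polygonal domains $\Psi_wO$, where $O$ is a component of $\square\setminus\bigcup_i\Psi_i\square$. Their boundaries are connected, because $K$ is a continuum, and are disjoint from $\partial_0K$. A side of $K_w$ is \emph{free} if it lies in the boundary of a hole and its relative interior meets no other cell of level $|w|$. The boundary of a hole is covered by free sides, apart from finitely many points. By symmetry, for each $j$ some $\Psi_vL_j$ is free.

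\begin{definition}
A regular Dirichlet form $(\E',\F')$ on $L^2(K,\mu)$ is \emph{self-similar with factor $s$} if $\mcC=\F'\cap C(K)$ satisfies
\[
\mcC=\{f\in C(K):f_i\in\F'\text{ for }1\le i\le N\},\qquad\E'(f)=s^{-1}\sum_{i=1}^N\E'(f_i)\quad\text{for }f\in\mcC.
\]
\end{definition}

The form is conservative if $\E'(1)=0$. In that case it is irreducible if and only if only constants have zero energy \cite[Section 2.1]{CF}. A resistance form on $K$ with a continuous resistance metric is a regular Dirichlet form with these two properties \cite{Ki}.

\subsection{The standard form}
We fix a self-similar $\mathscr G$-invariant resistance form $(\E,\F)$ as constructed in \cite{CQ1}. It is a strongly local regular Dirichlet form with $\F\subset C(K)$. We normalize its effective resistance $R$ by $R(L_1,L_3)=1$. We use the following results from \cite[Sections 4 and 5]{CQ2}, but not the uniqueness theorem of that paper.

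(F1). $2/k\le r<1$. With $\theta=-\log r/\log k$,
\[
|f(x)-f(y)|^2\le C|x-y|^\theta\E(f),\qquad R\big(x,K\setminus B(x,\rho)\big)\ge c\rho^\theta\quad(0<\rho\le\tfrac12).
\]

(F2). For $g\in C[0,1]$ let $[[g]]^2=\sum_{m\ge0}r^{-m}\sum_{l=0}^{k^m-1}\big(g((l+1)k^{-m})-g(lk^{-m})\big)^2$. A function $g\in C(\partial_0K)$ extends to $\F$ if and only if $\sum_j[[g|_{L_j}]]^2<\infty$, and the least energy of an extension is comparable to this sum.

By (F1), $\F/\mathbb R$ is a separable Hilbert space that embeds compactly in $C(K)/\mathbb R$. We write $\nu_{f,g}$ for the energy measures, normalized by $\nu_{f,g}(K)=\E(f,g)$. They satisfy the chain rule \cite{FOT}, and self-similarity gives
\begin{equation}\label{ssm}
\nu_{f,g}=r^{-n}\sum_{w\in W_n}(\Psi_w)_*\nu_{f_w,g_w}.
\end{equation}

For closed $F\ne\emptyset$, we say that $h\in\F$ is \emph{harmonic off $F$} if $\E(h,\phi)=0$ for all $\phi\in\F$ vanishing on $F$. By truncation, it suffices to test $\phi$ vanishing near $F$. Such an $h$ minimizes the energy given $h|_F$, and it obeys the maximum principle. Let $\mcH$ be the space of functions harmonic off $\partial_0K$. If $h\in\mcH$, then $h_w\in\mcH$ for all $w$.

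\begin{lemma}\label{basic}
(a). Let $U\ge0$ be harmonic off $F$. If $\phi\in\F$ satisfies $\phi\ge0$ on $F$ and $\phi=0$ on $F\cap\{U>0\}$, then $\E(U,\phi)\le0$.

(b). There is $\eps_0>0$ such that, if $U\ge0$ is harmonic off $K\setminus B(x,\rho)$ with $\rho\le\frac12$, then $U\ge U(x)/2$ on $B(x,\eps_0\rho)$.

(c). If $h^{(n)}\in\mcH$ have bounded energies and converge uniformly to $h$, then $h\in\mcH$, and $\E(h^{(n)}_w-h_w)\to0$ whenever $K_w\cap\partial_0K=\emptyset$.
\end{lemma}
\begin{proof}
(a). For $t>0$, the function $(U-t\phi)^+$ equals $U$ on $F$. Hence $\E(U)\le\E(U-t\phi)$, and we let $t\to0$.

(b). Let $e$ be the function of least energy with $e(x)=1$ and $e=0$ off $B(x,\rho)$. Then $U\ge U(x)e$, and $|1-e(y)|^2\le C(|x-y|/\rho)^\theta$ by (F1).

(c). The convergence is weak in $\F$, so $h\in\mcH$. Take $\chi\in\F$ with $\chi=1$ on $K_w$ and $\chi=0$ on $\partial_0K$, and let $g=h^{(n)}-h$. Then $\E(\chi g)=\E(g,\chi^2g)+\int g^2d\nu_{\chi,\chi}=\int g^2d\nu_{\chi,\chi}\to0$.
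\end{proof}

For $f\in\F$, let $Jf\in\mcH$ have the boundary values $x\mapsto f(x_1,1)$. Thus $Jf=f$ on $L_3$, and $Jf$ is constant on $L_2$ and on $L_4$. By (F2), $Jf$ exists and
\begin{equation}\label{J}
\E(Jf)\le C[[f|_{L_3}]]^2\le C\sum_{i\in W_{1,3}}[[f_i|_{L_3}]]^2\le C\sum_{i\in W_{1,3}}\E(f_i).
\end{equation}
Let $J_nf\in\F$ be obtained from $f$ by replacing $f_w$ with $Jf_w$ for each $w\in W_{n,1}$. Put
\[
\mathbf e_n(f)=r^{-n}\sum_{w\in W_{n,1}}\E(f_w).
\]

\begin{lemma}\label{bdry}
For every $f\in\F$, $\mathbf e_n(f)\to0$. The same holds along the other three sides.
\end{lemma}
\begin{proof}
The sequence $\mathbf e_n(f)$ decreases. By \eqref{J},
\[
\E(J_nf)\le\E(f)-\mathbf e_n(f)+C\big(\mathbf e_n(f)-\mathbf e_{n+1}(f)\big).
\]
Since $J_nf\to f$ uniformly, lower semicontinuity gives $\lim\mathbf e_n(f)=0$.
\end{proof}

The area estimate in the next proof is related to the bounds on martingale dimension in \cite{H,Y}.

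\begin{lemma}\label{level}
Let $f\in\F$.

(a). For almost every $t$, the set $\{f=t\}$ is totally disconnected.

(b). If $f$ is constant on each free side, then $f$ is constant.
\end{lemma}
\begin{proof}
(a). By (F1), $V_n(f)\le Cr^n\E(f)$. So for $g\in\F$, the set $(f,g)(K)\subset\mathbb R^2$ has area at most $\sqrt{V_n(f)V_n(g)}\to0$. By Fubini's theorem, for almost every $t$ the set $g(\{f=t\})$ is null, so $g$ is constant on each component of $\{f=t\}$. Apply this to countably many $g$ that separate points.

(b). On the boundary of a hole $f$ takes countably many values, so it is constant there. Extend $f$ to $\square$ by these constants. The extension is continuous, since a segment from a point of $K$ to a point of a hole meets the boundary of that hole. If $f$ is not constant, choose $t\in(\min f,\max f)$ as in (a) and different from all values on the holes. Then a totally disconnected compact set separates $\square$, which is impossible.
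\end{proof}

\section{Comparison of self-similar forms}\label{sec3}
\noindent\textbf{Basic setting in Section \ref{sec3}.} $(\E',\F')$ is a conservative regular Dirichlet form on $L^2(K,\mu)$, self-similar with factor $s$, and $\mcC=\F'\cap C(K)$. We set $\E'=\infty$ off $\F'$.

\begin{theorem}\label{comp}
If $(\E',\F')$ is irreducible, then $s=r$, $\F'=\F$ and $C^{-1}\E\le\E'\le C\E$.
\end{theorem}

\subsection{An upper bound}
We begin with a variant of the boundary extension in \cite[Section 4]{CQ2} that uses no symmetry.

\begin{proposition}\label{upper}
If $s>1/k$, then $\E'(f)\le C\liminf_ns^{-n}V_n(f)$ for every $f\in C(K)$.
\end{proposition}
\begin{proof}
\emph{Step 1. There is $\Xi\in\mcC^2$ that maps $K$ into $\square$ and is the identity on $\partial_0K$.}

By regularity, choose $p\in\mcC$ with $p=0$ on $L_4$ and $p=1$ on $L_2$. Also choose $\chi\in\mcC$ with $\chi=1$ on $L_1$ and $\chi=0$ on $\{x_2\ge1/k\}$. On the bottom row of level $n$, define a continuous function $p^{(n)}$ by $p^{(n)}_w=k^{-n}(l+p)$, where $w$ is the cell in position $l\in\{0,\dots,k^n-1\}$ from the left. Let $e=\chi\cdot(p^{(1)}-p)$ on the bottom row of level $1$, and $e=0$ elsewhere. Then $e\in\mcC$, and $e=0$ on $L_2\cup L_3\cup L_4$.

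Define $e^{(n)}\in\mcC$ by $e^{(n)}_w=k^{-n}e$ for $w\in W_{n,1}$, and by $0$ on the other cells. It equals $p^{(n+1)}-p^{(n)}$ on $L_1$, vanishes on the other three sides, and has energy $(sk)^{-n}\E'(e)$. So $p+\sum_{n\ge0}e^{(n)}$ converges uniformly and in $\F'$, and it equals $x_1$ on $L_1\cup L_2\cup L_4$. Add the analogous series along $L_3$ and truncate to $[0,1]$. This is the first coordinate of $\Xi$, and the second is built in the same way.

\emph{Step 2.} For $w\in W_n$ let $\psi^w=(1-c_0^{-1}k^nd(\cdot,K_w))^+$, and set $g=\sum_wf(x_w)\psi^w/\sum_w\psi^w$. Let $o_w$ be the sum of $\osc f_{w'}$ over the cells $K_{w'}$ of level $n$ such that $K_w$ and $K_{w'}$ both meet some cell of level $n$. Then $\sum_wo_w^2\le CV_n(f)$. By the choice of $c_0$, the function $g_w$ is $Co_w$-Lipschitz and $|g_w-f_w|\le Co_w$.

Extend $g_w$ to a $Co_w$-Lipschitz function $G^w$ on $\square$, and define $f^{(n)}$ by $f^{(n)}_w=G^w\circ\Xi$. This function equals $g$ on $\partial_nK$, so it is well defined and continuous. The contraction property of Dirichlet forms gives $\E'(G^w\circ\Xi)\le Co_w^2$. Thus $f^{(n)}\in\mcC$ and $\E'(f^{(n)})\le Cs^{-n}V_n(f)$. Since $f^{(n)}\to f$ uniformly, lower semicontinuity completes the proof.
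\end{proof}

Applying this to $\E$ and using (F1), we obtain a constant $C_*$ with
\begin{equation}\label{equiv}
C_*^{-1}\sup_nr^{-n}V_n(f)\le\E(f)\le C_*\liminf_nr^{-n}V_n(f)\quad\text{for }f\in C(K).
\end{equation}

\subsection{A consequence of irreducibility}
For $D_4$-symmetric energies on the standard carpet, the next lemma was proved in \cite{Y} by a different planar argument.

\begin{lemma}\label{gap}
Let $(\E',\F')$ be irreducible. If $f^{(j)}\in\mcC$, $0\le f^{(j)}\le1$ and $\E'(f^{(j)})\to0$, then $f^{(j)}-\int f^{(j)}d\mu\to0$ in $L^1(\mu)$.
\end{lemma}
\begin{proof}
If $f\in\mcC$ is constant near the support of $g\in\mcC$, then one of $f,g$ is constant on each small cell, so $\E'(f,g)=0$. Hence $\E'$ is strongly local, and its process $X$ is a conservative diffusion.

\emph{Step 1. From almost every point, $X$ can reach infinitely many holes.} Let $\Omega=K\setminus\partial_0K$. The functions in $\mcC$ with compact support in an open set form a core for the part of $\E'$ on that set \cite[Section 4.4]{FOT}. By self-similarity, the process killed on leaving $\Psi_w\Omega$ is therefore the image under $\Psi_w$ of the process killed on leaving $\Omega$, up to a constant time change.

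If $X$ almost surely never left $\Omega$, each $K_i$ would be invariant. So there are a side $L$ and a set $A\subset\Omega$ of positive measure from which $X$ leaves $\Omega$ through $L$ with positive probability. Choose $v$ so that $\Psi_vL$ lies in the boundary of a hole $O$. By ergodicity of the Bernoulli shift, almost every $x$ belongs to $\Psi_w\Psi_vA$ for infinitely many $w$. For almost every such $x$, the process hits $\partial(\Psi_wO)$ with positive probability for each of these $w$.

\emph{Step 2. Two independent paths meet with positive probability.} There are countably many holes. So there are distinct holes $O_1,O_2,O_3$ and a set of positive measure from which each $\partial O_b$ is hit with positive probability. Choose three independent points with law $\mu$, and run three conditionally independent paths from each. With positive probability, the $b$-th path from each point hits $\partial O_b$, for $b=1,2,3$. Stopping at these times gives three path connected compact subsets of $K$, each touching all three holes. They cannot be pairwise disjoint, since together with the holes they would form a $K_{3,3}$ minor in the plane.

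Let $p(x,y)$ be the probability that the traces up to time $T$ of independent paths from $x$ and $y$ intersect. We have shown that $\iint p\,d\mu\,d\mu>0$ for some $T$.

\emph{Step 3.} The Lyons--Zheng decomposition \cite[Section 5.7]{FOT} and Doob's inequality give $\mathbb E_\mu\sup_{t\le T}|f(X_t)-f(X_0)|^2\le C\E'(f)$ for $f\in\mcC$. Hence
\begin{equation}\label{nonlocal}
\iint p(x,y)|f(x)-f(y)|^2\mu(dx)\mu(dy)\le C\E'(f).
\end{equation}
Given any subsequence, pass to a further one along which $f^{(j)}$ converges weakly in $L^2$. The limit has zero energy, so it is a constant $a$. Let $q=\int p(\cdot,y)\mu(dy)$. Then $\int p(\cdot,y)f^{(j)}(y)\mu(dy)\to aq$ pointwise and boundedly, so \eqref{nonlocal} gives $q\cdot(f^{(j)}-a)\to0$ in $L^2$. Every weak limit point of $|f^{(j)}-a|$ has zero energy and vanishes on $\{q>0\}$, so it is zero. Thus $f^{(j)}\to a$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
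If $s>r$, then Proposition \ref{upper} and \eqref{equiv} give $\E'=0$ on $\F$, contrary to irreducibility. So $s\le r<1$.

Let $f\in\mcC$, and let $m_w$ be a median of $f_w$ with respect to $\mu$. If $m_i\ne m_\emptyset$, the truncation of $(f-m_\emptyset)/(m_i-m_\emptyset)$ to $[0,1]$ equals $0$ on a set of measure at least $1/2$, and equals $1$ on a set of measure at least $1/(2N)$. By Lemma \ref{gap}, its energy is bounded below. So $|m_i-m_\emptyset|^2\le C\E'(f)$. Applying this to $f_w$ gives $|m_{wi}-m_w|^2\le Cs^{|w|}\E'(f)$. Summing along the address of a point, we get $(\osc f)^2\le C\E'(f)$, and hence
\[
r^{-n}V_n(f)\le C(s/r)^n\E'(f).
\]
If $s<r$, then \eqref{equiv} makes every $f\in\mcC$ constant, contrary to regularity. So $s=r$, $\mcC\subset\F$ and $\E\le C\E'$ on $\mcC$. Proposition \ref{upper} gives $\F\subset\mcC$ and $\E'\le C\E$. Thus $\mcC=\F$ is both complete and dense in $\F'$.
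\end{proof}

\section{Vanishing of the flux}\label{sec4}
From now on we work with the standard form. Consider two conditions on $h\in\F$.

(H1). $h$ is constant on $\Psi_wL_1$ for every word $w$.

(H2). There is a segment $I\subset L_1$ of positive length such that, for infinitely many $n$, some $\zeta^{(n)}\in\F$ satisfies
\[
0\le\zeta^{(n)}\le2,\qquad\zeta^{(n)}\ge1\text{ on }I,\qquad\zeta^{(n)}=0\text{ on }L_2\cup L_3\cup L_4,
\]
and $\E(h_w,\zeta^{(n)})=0$ for all $w\in W_n$.

Both conditions pass from $h$ to $h_w$ and to $h\circ\Gamma_h$. Under (H1), $h$ is constant on each line $x_2=1-k^{-n}$, hence on $L_3$. So it is constant on every horizontal side of every cell.

\begin{theorem}\label{flux}
Let $h$ be harmonic off $L_1\cup L_2\cup L_3$ and satisfy (H1) or (H2). If $w\in W_{n,4}$ and $K_w\cap(L_1\cup L_3)=\emptyset$, then $h_w$ is harmonic off $L_2$.
\end{theorem}

\noindent\textbf{Basic setting in Section \ref{sec4}.} Let $\Sigma=L_2\cup L_3$. Let $\mcT$ be the set of $\phi\in\F$ vanishing near $\Sigma$. Let $\mcY$ be the set of functions that vanish on $L_1$ and are harmonic off $L_1\cup\Sigma$. Let $u$ be harmonic off $L_1\cup L_3$, with $u=0$ on $L_1$ and $u=1$ on $L_3$.
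\vspace{0.2cm}

We have $\E(u)=1$. Also $u\circ\Gamma_h=u$, so copies of $u$ can be glued along a row. If $f$ is constant on $L_1$ and on $L_3$, then $\E(f,u)=f|_{L_3}-f|_{L_1}$. If $f=0$ on $L_1$, then Lemma \ref{basic} (a), applied to $1-u$, gives
\begin{equation}\label{umax}
\E(f,u)\le\max_{L_3}f.
\end{equation}
For $f,\phi\in\F$ and $v\in\{u,1-u\}$, the product rule and (F1) give
\begin{equation}\label{err}
|\E(f_w,\phi_wv)-\phi(x_w)\E(f_w,v)|\le C\sqrt{\E(f_w)\E(\phi_w)}.
\end{equation}

\begin{lemma}\label{formula}
For $f\in\mcY$ and $\phi\in\mcT$,
\[
-\E(f,\phi)=\lim_{n\to\infty}r^{-n}\sum_{w\in W_{n,1}}\phi(x_w)\E(f_w,u).
\]
\end{lemma}
\begin{proof}
Let $v^{(n)}\in\F$ be a copy of $1-u$ on each cell of $W_{n,1}$, and $0$ elsewhere. Since $\phi\cdot(1-v^{(n)})$ vanishes on $L_1\cup\Sigma$, we have $\E(f,\phi)=\E(f,\phi v^{(n)})$. Expand the right side over the cells. By \eqref{err} and Lemma \ref{bdry}, the total error is at most $C\sqrt{\mathbf e_n(f)\mathbf e_n(\phi)}\to0$.
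\end{proof}

\begin{lemma}\label{caseA}
If $f\in\mcY$ satisfies (H1), then $f$ is harmonic off $\Sigma$.
\end{lemma}
\begin{proof}
The number $\E(f_w,u)$ is the same for all $w\in W_{n,1}$. So the sums in Lemma \ref{formula} are multiples of Riemann sums, and there is a constant $\beta$ with
\[
-\E(f,\phi)=\beta\int_{L_1}\phi\,dx_1\quad\text{for }\phi\in\mcT.
\]
We must show that $\beta=0$.

Let $j$ be the largest integer such that the squares of level $1$ include the bottom $j$ rows of the $1/k$ grid. Then $1\le j<k$. The remaining squares do not cover the segment $[0,1]\times\{j/k\}$, since otherwise they would contain one more full row. For $n\ge1$, let $A_n=K\cap\{x_2\le jk^{-n}\}$, and let $\ell_n$ be its top segment. Then $A_n$ is a union of cells of level $n$, and some interior point of $\ell_n$ has a neighbourhood in $K$ contained in $A_n$. Let $\E_{A_n}$ be the part of $\E$ contributed by the cells in $A_n$.

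For $m>n$, let $v^{(m)}$ be a copy of $u$ on each cell in the top row of level $m$ of $A_n$, and $0$ on the rest of $A_n$. For $\phi\in\mcT$, the function $\phi\cdot(1-v^{(m)})$ on $A_n$ extends by zero to an element of $\mcT$ equal to $\phi$ on $L_1$. Therefore
\[
\E_{A_n}(f,\phi)+\beta\int_{L_1}\phi\,dx_1=\E_{A_n}(f,\phi v^{(m)}).
\]
Again $\E(f_w,u)$ is the same for all cells in that top row. Letting $m\to\infty$ and using \eqref{err} and Lemma \ref{bdry}, we see that the right side equals $\beta_n\int_{\ell_n}\phi\,dx_1$, with $\beta_n$ independent of $\phi$.

Take $\phi\ge0$ supported near the point of $\ell_n$ found above, and positive at that point. Then $\E_{A_n}(f,\phi)=\E(f,\phi)=0$, so $\beta_n=0$. Hence, for every $\phi\in\mcT$,
\[
\Big|\beta\int_{L_1}\phi\,dx_1\Big|=|\E_{A_n}(f,\phi)|\le\sqrt{\mathbf e_{n-1}(f)\mathbf e_{n-1}(\phi)}\to0.\qedhere
\]
\end{proof}

Let $U\in\mcY$ be nonnegative. By Lemma \ref{basic} (a), $-\E(U,\phi)\ge0$ whenever $\phi\in\mcT$ is nonnegative on $L_1$. So there is a Radon measure $\omega_U$ on $L_1\setminus\{q_2\}$ with $-\E(U,\phi)=\int\phi\,d\omega_U$ for $\phi\in\mcT$.

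\begin{lemma}\label{spread}
Let $I\subset L_1$ be a segment of positive length, and let $I_n=\bigcup_{w\in W_{n,1}}\Psi_wI$. There is $c>0$ such that, for all nonnegative $U\in\mcY$ and $\phi\in\mcT$,
\[
\liminf_{n\to\infty}\int_{I_n}\phi\,d\omega_U\ge c\int\phi\,d\omega_U.
\]
\end{lemma}
\begin{proof}
We may assume that $I$ avoids $q_1$ and $q_2$. Fix a nonzero $\xi\in\mcH$ with $0\le\xi\le1$ and $\xi=0$ on $L_1\cup L_2\cup L_4$. Fix $\eta\in\F$ with $0\le\eta\le1$, $\eta=0$ on $\partial_0K\setminus I$, and $\eta=1$ near the midpoint $z$ of $I$. By Lemma \ref{basic} (a), $c'=-\E(\xi,\eta)\ge0$.

Suppose that $c'=0$. Applying Lemma \ref{basic} (a) to $\|\psi\|_\infty\eta\pm\psi$ shows that $\E(\xi,\psi)=0$ for all $\psi\in\F$ supported near $z$. Since $\xi(z)=0$, Lemma \ref{basic} (b) makes $\xi$ vanish near $z$, and then on the connected set $K\setminus\partial_0K$. This contradiction shows that $c'>0$.

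Let $n$ be large, and let $w\in W_{n,1}$ be such that $K_w$ meets the support of $\phi$. Put $a_w=\min_{L_3}U_w$. By the maximum principle $U_w-a_w\xi\ge0$, and this function vanishes on $L_1$. So Lemma \ref{basic} (a) gives
\[
\omega_U(\Psi_wI)\ge-r^{-n}\E(U_w,\eta)\ge c'r^{-n}a_w.
\]
Open balls of radius $k^{-n}$ centred on $\Psi_wL_3$ miss $L_1\cup\Sigma$. A bounded number of applications of Lemma \ref{basic} (b) along this side gives $\max_{L_3}U_w\le Ca_w$. By \eqref{umax}, $r^{-n}\E(U_w,u)\le C\omega_U(\Psi_wI)$. Insert this into Lemma \ref{formula} and use the uniform continuity of $\phi$.
\end{proof}

\begin{lemma}\label{caseB}
Let $f\in\mcY$, and let $I$ and $\zeta^{(n)}$ have the three displayed properties in (H2). If $\E(f_w,\zeta^{(n)})=0$ for all $w\in W_{n,1}$ and infinitely many $n$, then $f$ is harmonic off $\Sigma$.
\end{lemma}
\begin{proof}
Let $U\in\mcY$ equal $|f|$ on $L_1\cup\Sigma$. Then $U\pm f\ge0$. Since $\omega_{U+f}+\omega_{U-f}=2\omega_U$, there is a function $\rho$ with $|\rho|\le1$ such that $-\E(f,\phi)=\int\phi\rho\,d\omega_U$ for $\phi\in\mcT$.

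Let $Z^{(n)}$ be the function on $L_1$ that equals $\zeta^{(n)}\circ\Psi_w^{-1}$ on $\Psi_wL_1$, for each $w\in W_{n,1}$. Along a subsequence of the given integers $n$, these functions converge weak-$*$ in $L^\infty(\omega_U)$ to some $Z$. Lemma \ref{spread} gives $Z\ge c>0$. The hypothesis says that $Z^{(n)}\rho\,\omega_U$ gives zero total mass to each $\Psi_wL_1$ not containing $q_2$. By uniform continuity, $\int\phi Z^{(n)}\rho\,d\omega_U\to0$ for $\phi\in\mcT$. Thus $Z\rho=0$, and so $\rho=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flux}]
Let $v,v'\in W_{n,4}$ be consecutive cells with $v$ above $v'$. Put $g=h_{v'}\circ\Gamma_v$ and $f=h_v-g$. Both $h_v$ and $g$ are harmonic off $L_1\cup\Sigma$, and they agree on $L_1$. So $f\in\mcY$.

Let $\phi\in\F$ vanish on $\Sigma$. Place $\phi$ on the upper cell, its mirror image on the lower cell, and $0$ elsewhere. The result belongs to $\F$ and vanishes on $L_1\cup L_2\cup L_3$. Hence $\E(h_v,\phi)+\E(g,\phi)=0$, that is,
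\begin{equation}\label{odd}
\E(f,\phi)=2\E(h_v,\phi)=-2\E(g,\phi).
\end{equation}
If $h$ satisfies (H1), so does $f$. If $h$ satisfies (H2), take $\tau\in W_{m,1}$ and let $\phi$ be $\zeta^{(n+m)}\circ\Psi_\tau^{-1}$, extended by zero. Then \eqref{odd} gives $\E(f_\tau,\zeta^{(n+m)})=2\E(h_{v\tau},\zeta^{(n+m)})=0$. In either case, Lemma \ref{caseA} or \ref{caseB} shows that $f$ is harmonic off $\Sigma$. By \eqref{odd}, $h_v$ is harmonic off $L_2\cup L_3$, and $h_{v'}$ is harmonic off $L_1\cup L_2$.

The cell $w$ in the theorem has a neighbour in $W_{n,4}$ both above and below, so $h_w$ has both properties. If $\phi=0$ on $L_2$, write $\phi=\phi\cdot(1-u)+\phi u$ to get $\E(h_w,\phi)=0$.
\end{proof}

\section{Harmonic functions on a comb}\label{sec5}
Let $\mcX\subset\F/\mathbb R$ be the space of functions harmonic off $L_3$. The vertical sides of the cells along $L_1$ form the teeth of a comb. The hypothesis of the next theorem says that no current crosses this comb.

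\begin{theorem}\label{comb}
If $h_w\in\mcX$ for all $n\ge0$ and $w\in W_{n,1}$, then $h$ is constant on $L_1$.
\end{theorem}

\subsection{A positive cone}
For $a,b\in K$, define $G_{ab}\in\F/\mathbb R$ by $\E(G_{ab},\phi)=\phi(b)-\phi(a)$. Part (a) below is the analogue of a familiar property of circular planar networks \cite{CIM}. Part (b) is a reflection argument of the kind used in \cite{BB}.

\begin{lemma}\label{mono}
(a). For distinct $a,b\in\partial_0K$, the function $G_{ab}$ is nondecreasing along both arcs of $\partial_0K$ from $a$ to $b$.

(b). $\Phi=G_{q_4q_1}-G_{q_1q_2}$ is nondecreasing along $L_3$ from $q_4$ to $q_3$.
\end{lemma}
\begin{proof}
Let $g\in\F$, and let $D\ne K$ be a component of $\{g>t\}$. Then $\phi=(g-t)1_D$ belongs to $\F$, as the limit of the functions $(g-t-\eps)^+1_D$. Strong locality gives $\E(g,\phi)=\E(\phi)>0$. For $g=G_{ab}$ this forces $b\in D$. Likewise, each proper component of $\{G_{ab}<t\}$ contains $a$. All these components are path connected.

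(a). Suppose that $a,x,y,b$ occur in this order on an arc and $G_{ab}(x)>t>G_{ab}(y)$. Join $x$ to $b$ in $\{G_{ab}>t\}$, and $y$ to $a$ in $\{G_{ab}<t\}$. These are disjoint paths in $\square$ whose endpoints interlace on the boundary, which is impossible.

(b). We have $\E(\Phi,\phi)=2\phi(q_1)-\phi(q_2)-\phi(q_4)$, so $\Phi\circ\Gamma_d=\Phi$. Suppose that $x,y\in L_3$, with $x$ to the left of $y$ and $\Phi(x)>t>\Phi(y)$. As above, join $x$ to $q_1$ in $\{\Phi>t\}$, and join $y$ to $q_2$ or $q_4$ in $\{\Phi<t\}$. Fold both paths into the triangle $\{x_1\le x_2\}$ by $\Gamma_d$. They remain disjoint, and the second now ends at $q_4$. But $q_1,q_4,x,y$ occur in this cyclic order on the boundary of the triangle, a contradiction.
\end{proof}

Let $a_0,a_1,\dots$ be points in clockwise order on $\partial_0K$, and put $G^j=G_{a_{j-1}a_j}$. Lemma \ref{mono} (a) gives
\begin{equation}\label{sign}
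\E(G^i,G^j)=G^i(a_j)-G^i(a_{j-1})\le0\quad\text{for }i\ne j.
\end{equation}
The space $\mcX$ is the closed span of the $G_{ab}$ with $a,b\in L_3$. Let $\mcX^+$ be the closed convex cone generated by those with $a$ to the left of $b$. Put
\[
\delta(h)=h(q_2)-h(q_1),\qquad\Delta(h)=h(q_3)-h(q_4).
\]

\begin{lemma}\label{cone}
We have $\mcX=\mcX^+-\mcX^+$. Moreover, $0\le2\delta(h)\le\Delta(h)$ for $h\in\mcX^+$.
\end{lemma}
\begin{proof}
Let $h=\sum_j\psi_jG^j$ for a finite partition of $L_3$, and put $h^{\oplus}=\sum_j\psi_j^+G^j$ and $h^{\ominus}=\sum_j\psi_j^-G^j$. By \eqref{sign}, $\E(h^\oplus)+\E(h^\ominus)\le\E(h)$. Such $h$ are dense in $\mcX$, and $\mcX^+$ is weakly closed. The first claim follows by weak compactness.

For the second, it suffices to take a generator $h=G_{ab}$. Lemma \ref{mono} (a) gives $h(q_1)\le h(q_2)\le h(q_3)$. Lemma \ref{mono} (b) gives
\[
h(q_1)-h(q_4)-\delta(h)=\E(h,\Phi)=\Phi(b)-\Phi(a)\ge0.
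\]
Adding the increments along $L_4$, $L_1$ and $L_2$ gives $\Delta(h)\ge2\delta(h)$.
\end{proof}

\subsection{Cutting along the teeth}
Fix $n\ge1$. For families $\phi=(\phi_w)_{w\in W_n}$ of functions in $\F$, put $\E^{n}(\phi)=r^{-n}\sum_w\E(\phi_w)$. We regard $\phi_w$ as a function on $K_w$. Let $\F^{n}$ consist of the families that agree at all common points of cells with $x_2\ge k^{-n}$. Thus $\F\subset\F^n$, and elements of $\F^n$ may jump between neighbouring cells of the bottom row, except at their top corners. Modulo constants, $\F^n$ is a Hilbert space.

The definition of $J_n$ makes sense on $\F^n$. It gives a map $J_n:\F^n\to\F$ that preserves the values on $\{x_2\ge k^{-n}\}$ and satisfies $\E(J_n\phi)\le C\E^n(\phi)$, with $C$ independent of $n$. Define a bounded linear map $\Pi_n:\mcX\to\F^n/\mathbb R$ by
\[
\E^n(\Pi_nh,\phi)=\E(h,J_n\phi)\quad\text{for }\phi\in\F^n.
\]
In other words, we cut the carpet and keep the current through $L_3$ unchanged.

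\begin{lemma}\label{cut}
Let $h\in\mcX$.

(a). If $h_w\in\mcX$ for all $w\in W_{n,1}$, then $\Pi_nh=h$.

(b). $\sum_{w\in W_{n,1}}\Delta((\Pi_nh)_w)\to\delta(h)$ as $n\to\infty$.

(c). If $h\in\mcX^+$, then $(\Pi_nh)_w\in\mcX^+$ for all $w\in W_{n,1}$.
\end{lemma}
\begin{proof}
For $\phi\in\F^n$,
\[
\E^n(\Pi_nh-h,\phi)=r^{-n}\sum_{w\in W_{n,1}}\E(h_w,J\phi_w-\phi_w).
\]
This proves (a), because $J\phi_w-\phi_w$ vanishes on $L_3$. It also gives $\E^n(\Pi_nh-h)\le C\mathbf e_n(h)\to0$. The sum in (b) telescopes to $\Pi_nh(1,k^{-n})-\Pi_nh(0,k^{-n})$. So (b) follows from (F1) applied to $J_n(\Pi_nh-h)$.

(c). It suffices to take a generator $h=G_{ab}$. Then $\E^n(\Pi_nh,\phi)=\phi(b)-\phi(a)$.

\emph{Step 1. A finite network.} Let $V$ be a finite subset of $\partial_nK\cap\{x_2\ge k^{-n}\}$ that contains $a$, $b$ and all corners of cells of level $n$ in that region. Let $\F^V\supset\F^n$ consist of the families that agree at the points of $V$. Join the centre of each square $\Psi_w\square$ by straight segments to the points of $V$ on its boundary. This gives a plane graph $\mathcal G$. It is connected, since any two intersecting squares share a point of $V$.

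Let $H^V\in\F^V/\mathbb R$ represent the functional $\phi\mapsto\phi(b)-\phi(a)$ on $\F^V$. A unit flow $\iota$ from $a$ to $b$ on $\mathcal G$ determines a family $H(\iota)$, up to a constant on each cell, by
\[
r^{-n}\E(H(\iota)_w,\phi)=\sum_{p\in V\cap K_w}\iota(w,p)\,\phi(\Psi_w^{-1}p)\quad\text{for }\phi\in\F.
\]
Here $\iota(w,p)$ is the flow from the centre of $\Psi_w\square$ to $p$. The orthogonal projection of $H(\iota)$ onto $\F^V/\mathbb R$ is $H^V$. Moreover, $H^V$ is itself of the form $H(\iota)$, because on each cell it is harmonic off the points of $V$, and its currents satisfy Kirchhoff's law. Hence $H^V$ is the unique minimizer of $\E^n$ among the $H(\iota)$.

\emph{Step 2. The dual network.} Add to $\mathcal G$ an edge from $b$ to $a$ along a semicircle above $\square$. Unit flows correspond to functions $\psi$ on the faces of the enlarged graph, with $\psi=0$ on the unbounded face and $\psi=1$ on the bounded face adjacent to the new edge. The flow along an edge is the value of $\psi$ on its left minus the value on its right.

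For a given $w$, the points of $V$ divide the boundary of $\Psi_w\square$ into arcs, each lying in one face. Let $\psi_j$ be the value on the $j$-th arc in clockwise order. Let $G^j$ correspond to its endpoints as in \eqref{sign}, after rescaling by $\Psi_w^{-1}$. Then $H(\iota)_w=r^n\sum_j\psi_jG^j$. Since $\sum_jG^j=0$,
\[
\E\Big(\sum_j\psi_jG^j\Big)=\sum_{i<j}\big(-\E(G^i,G^j)\big)(\psi_i-\psi_j)^2.
\]
The coefficients are nonnegative by \eqref{sign}. So replacing $\psi$ by $\psi^+$ does not increase the energy, and $H^V$ is represented by some $\psi\ge0$.

For $w\in W_{n,1}$, all points of $V\cap K_w$ lie on the top side. The arc formed by the other three sides meets $L_1$, so it lies in the unbounded face, where $\psi=0$. Therefore $H^V_w\in\mcX^+$.

\emph{Step 3.} Let $V$ increase to a set that is dense in each $K_w\cap K_{w'}\cap\{x_2\ge k^{-n}\}$, $w\ne w'$. The closed subspaces $\F^V/\mathbb R$ decrease to $\F^n/\mathbb R$, and the $H^V$ are successive orthogonal projections. So $H^V\to\Pi_nh$ in energy, and (c) follows.
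\end{proof}

\begin{proof}[Proof of Theorem \ref{comb}]
For $g\in\mcX$ put
\[
\|g\|_*=\inf\{\delta(g')+\delta(g''):g=g'-g'',\ g',g''\in\mcX^+\}.
\]
By Lemma \ref{cone}, $|\delta(g)|\le\|g\|_*<\infty$. Let $S_n=\sum_{w\in W_{n,1}}\|h_w\|_*$.

Write $h=g'-g''$ with $g',g''\in\mcX^+$. By Lemma \ref{cut} (a) and (c), for $w\in W_{n,1}$ the identity $h_w=(\Pi_ng')_w-(\Pi_ng'')_w$ is a decomposition into elements of $\mcX^+$. Lemmas \ref{cone} and \ref{cut} (b) give
\[
S_n\le\frac12\sum_{w\in W_{n,1}}\Big(\Delta((\Pi_ng')_w)+\Delta((\Pi_ng'')_w)\Big)\longrightarrow\frac{\delta(g')+\delta(g'')}2.
\]
Hence $\limsup_nS_n\le S_0/2<\infty$. Each $h_w$ with $w\in W_{m,1}$ satisfies the hypothesis of the theorem as well. Summing the same inequality over these $w$ gives $\limsup_nS_n\le S_m/2$ for every $m$. It follows that $S_n\to0$.

Since $|\delta(h)|\le S_n$, we get $\delta(h)=0$. Applying this to all $h_w$ along $L_1$ and using continuity proves the theorem.
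\end{proof}

\section{An orthogonality theorem}\label{sec6}
The goal of this section is the following result.

\begin{theorem}\label{orth}
Let $h,g\in\mcH$. If $\E(h_w,g_{w'})=0$ whenever $|w|=|w'|$, then $h$ or $g$ is constant.
\end{theorem}

\begin{proposition}\label{free}
If $h\in\mcH$ satisfies (H1) or (H2), then $h$ is constant on every vertical free side. If $h\in\mcH$ satisfies (H1), then $h$ is constant.
\end{proposition}
\begin{proof}
Using $\Gamma_h$, it suffices to consider a free side $\Psi_\tau L_4$. Then $h_\tau$ is harmonic off $L_1\cup L_2\cup L_3$. Let $w\in W_{n,4}$ with $K_w\cap(L_1\cup L_3)=\emptyset$. By Theorem \ref{flux}, $h_{\tau wv}$ is harmonic off $L_2$ for all $m\ge0$ and $v\in W_{m,4}$. Theorem \ref{comb}, applied to $h_{\tau w}\circ\Gamma_d$, shows that $h_\tau$ is constant on $\Psi_wL_4$. These countably many segments cover the relative interior of $L_4$, so $h_\tau$ is constant on $L_4$.

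Under (H1), $h$ is also constant on the horizontal free sides, and Lemma \ref{level} (b) applies.
\end{proof}

With $C_*$ as in \eqref{equiv}, let
\[
\mathcal K=\{h\in\mcH:\min h=0,\ \max h=1,\ \E(h)\le4C_*\}.
\]
This set is compact in $C(K)$, by (F1) and Lemma \ref{basic} (c). For nonconstant $f$, write $\widehat f=(f-\min f)/\osc f$.

\begin{lemma}\label{select}
Let $f\in\F$ be nonconstant, with $f_w\in\mcH$ for all sufficiently long $w$. For all large $n$, and any numbers $a_w\ge0$ with $\sum_{w\in W_n}a_w\le r^n\E(f)$, there is $w\in W_n$ such that $\widehat{f_w}\in\mathcal K$ and $a_w\le4C_*(\osc f_w)^2$.
\end{lemma}
\begin{proof}
For large $n$, \eqref{equiv} gives $\sum_w(\E(f_w)+a_w)\le2r^n\E(f)\le4C_*V_n(f)$. So some $w$ with $\osc f_w>0$ satisfies $\E(f_w)+a_w\le4C_*(\osc f_w)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
Suppose that $g$ is not constant. We first note that
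\begin{equation}\label{measzero}
\nu_{h_w,g_{w'}}=0\quad\text{whenever }|w|=|w'|.
\end{equation}
Indeed, \eqref{ssm} writes this measure as a sum of pieces that live on arbitrarily small cells and have total mass zero. The sum of their total variations is at most $\sqrt{\E(h_w)\E(g_{w'})}$. So every continuous function has integral zero.

By Lemma \ref{select}, for each large $n$ there is $w'\in W_n$ with $g^{(n)}:=\widehat{g_{w'}}\in\mathcal K$. Along a subsequence, $g^{(n)}$ converges uniformly to some $g^{(\infty)}\in\mathcal K$. By Proposition \ref{free}, there is a word $v$ such that $\gamma=g^{(\infty)}_v$ is not constant on $L_1$. Put $\gamma^{(n)}=g^{(n)}_v$.

By Lemma \ref{level} (a), there is $z\in L_1\setminus\{q_1,q_2\}$ such that $\{\gamma=t\}$ is totally disconnected for $t=\gamma(z)$. This compact set has clopen subsets of arbitrarily small diameter containing $z$. So $z$ has an open neighbourhood $D$ in $K$ whose closure misses $L_2\cup L_3\cup L_4$, with $|\gamma-t|>2\eps$ on the relative boundary of $D$ for some $\eps>0$.

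Choose $\Theta\in C_c^1(t-\eps,t+\eps)$ with $0\le\Theta\le2$ and $\Theta(t)=2$. For large $n$ in the subsequence, $\Theta(\gamma^{(n)})$ vanishes near the boundary of $D$. Hence
\[
\zeta^{(n+|v|)}:=1_D\,\Theta(\gamma^{(n)})\in\F.
\]
By uniform convergence, these functions are at least $1$ on a fixed segment of $L_1$ around $z$. For $w\in W_{n+|v|}$, the chain rule and \eqref{measzero} give
\[
\E(h_w,\zeta^{(n+|v|)})=\int_D\Theta'(\gamma^{(n)})\,d\nu_{h_w,\gamma^{(n)}}=0.
\]
Thus $h$ satisfies (H2), and it is constant on every vertical free side by Proposition \ref{free}.

The pair $h\circ\Gamma_d$, $g\circ\Gamma_d$ satisfies the same hypothesis. So $h$ is constant on every horizontal free side too. By Lemma \ref{level} (b), $h$ is constant.
\end{proof}

\section{Uniqueness and convergence}\label{sec7}
For a bounded quadratic form $B$, let $\mcR B(f)=r^{-1}\sum_iB(f_i)$. Then $\mcR\E=\E$ and $\|\mcR B\|\le\|B\|$. We use the same letter for a quadratic form and its symmetric bilinear form.

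\begin{proposition}\label{tower}
Let $B_n$, $n\ge0$, be bounded quadratic forms with $\sup_n\|B_n\|<\infty$ and $B_n=\mcR B_{n+1}$. Then $B_0$ is a multiple of $\E$.
\end{proposition}
\begin{proof}
Let $m$ and $M$ be the infimum and the supremum of $B_n(f)/\E(f)$ over all $n$ and all nonconstant $f$. Suppose that $m<M$. The forms $P_n=B_n-m\E$ and $Q_n=M\E-B_n$ are nonnegative and satisfy the same recursion as $B_n$.

We claim that $\inf_{\mathcal K}P_n\to0$. Given $\eps>0$, choose $n_0$ and $f$ with $P_{n_0}(f)<\eps\E(f)$. Let $H_jf$ be harmonic off $\partial_jK$ and equal to $f$ there. Then $H_jf\to f$ uniformly and $\E(H_jf)\le\E(f)$, so
\begin{equation}\label{pw}
\E(f-H_jf)\to0.
\end{equation}
We may therefore assume that $f_w\in\mcH$ for all long $w$. Lemma \ref{select}, with $a_w=\eps^{-1}P_{n_0+n}(f_w)$, gives $\inf_{\mathcal K}P_{n_0+n}\le4C_*\eps$ for all large $n$. This proves the claim. In the same way, $\inf_{\mathcal K}Q_n\to0$.

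Choose $h^{(n)},g^{(n)}\in\mathcal K$ with $P_n(h^{(n)})\to0$ and $Q_n(g^{(n)})\to0$. Along a subsequence they converge uniformly to some $h,g\in\mathcal K$. For $w,w'\in W_j$, the recursion gives $P_{n+j}(h^{(n)}_w)\to0$ and $Q_{n+j}(g^{(n)}_{w'})\to0$. Since $(M-m)\E=P_{n+j}+Q_{n+j}$, the Cauchy--Schwarz inequality for these two forms gives
\[
\E(h^{(n)}_w,g^{(n)}_{w'})\to0.
\]
If $K_w\cap\partial_0K=\emptyset$, the first argument converges strongly by Lemma \ref{basic} (c), and the second converges weakly. Hence $\E(h_w,g_{w'})=0$ for such $w$.

Since $K\setminus\partial_0K$ is connected and dense, there is $v$ such that $K_v\cap\partial_0K=\emptyset$ and $h_v$ is not constant. Choose $v'$ of the same length such that $g_{v'}$ is not constant. The pair $h_v,g_{v'}$ contradicts Theorem \ref{orth}.
\end{proof}

\noindent\textbf{Remark.} Proposition \ref{tower} does not require self-similarity. It only asks that cells of the same level carry translates of one form. The forms in \cite[Theorem 2.7]{CCQ} give rise to such a sequence by \cite[Section 3]{CCQ}, so that theorem is a special case.

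\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{comp}, $s=r$, $\F'=\F$, and $\E'$ is a bounded form with $\mcR\E'=\E'$. Apply Proposition \ref{tower} with $B_n=\E'$.
\end{proof}

The first step below is a standard passage from a trivial tail to mixing, compare \cite{L}. The second is an infinite-dimensional version of Kusuoka's invariant matrix \cite{Ku}.

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1. For $f,g\in\F$,}
\begin{equation}\label{merge}
\sup_{\|B\|\le1}\big|\E(g)\,\mcR^nB(f)-\E(f)\,\mcR^nB(g)\big|\to0.
\end{equation}
Otherwise there are $n_l\to\infty$ and forms $B^{(l)}$ with $\|B^{(l)}\|\le1$ along which this expression stays away from zero. By separability and a diagonal argument, we may assume that $\mcR^{n_l-j}B^{(l)}$ converges pointwise to a form $B_j$, for each $j\ge0$. Then $\|B_j\|\le1$ and $B_j=\mcR B_{j+1}$. By Proposition \ref{tower}, $B_0$ is a multiple of $\E$, a contradiction.

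\emph{Step 2. An invariant trace.} Identify bounded forms with self-adjoint operators on $\F/\mathbb R$, and let $S_if=r^{-1/2}f_i$. Then $\mcR B=\sum_iS_i^*BS_i$, so $\mcR$ preserves compact operators.

Fix $f$ with $\E(f)=1$. We have $\mcR^nB(f)=\tr(\sigma_nB)$, where $\sigma_n=r^{-n}\sum_{w\in W_n}f_w\otimes f_w$ is positive and has trace one. The trace class is the dual of the compact operators. So a subsequence of the Ces\`aro means of $\sigma_n$ converges weak-$*$ to a positive trace class operator $\sigma$. For compact $B$ we get $\tr(\sigma\mcR B)=\tr(\sigma B)$. Thus $\sum_iS_i\sigma S_i^*=\sigma$, and the trace identity holds for all bounded $B$.

We check that $\sigma\ne0$. The variance $\mathrm{Var}$ with respect to $\mu$ is a compact form. By the compact embedding into $C(K)/\mathbb R$, for each $\eps>0$ there is $C_\eps$ with $(\osc g)^2\le\eps\E(g)+C_\eps\mathrm{Var}(g)$ on $\F$. Now \eqref{equiv} gives
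\[
1\le C_*\eps+C_*C_\eps\liminf_n\mcR^n\mathrm{Var}(f).
\]
Taking $\eps$ small shows that $\tr(\sigma\mathrm{Var})>0$.

\emph{Step 3.} Normalize $\sigma$ to have trace one, and write $\sigma=\sum_j\varphi^{(j)}\otimes\varphi^{(j)}$. Then $c(B)=\tr(\sigma B)$ satisfies $c(\mcR B)=c(B)$. For every $f\in\F$,
\[
\mcR^nB(f)-c(B)\E(f)=\sum_j\Big(\E(\varphi^{(j)})\,\mcR^nB(f)-\E(f)\,\mcR^nB(\varphi^{(j)})\Big).
\]
For $\|B\|\le1$, the $j$-th term is at most $2\E(f)\E(\varphi^{(j)})$ in absolute value. The theorem follows from \eqref{merge} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
For $B(f)=\E(f-H_0f)$ we have $\mcR^nB(f)=\E(f-H_nf)\to0$ by \eqref{pw}. So $c(B)=0$, and every $\varphi^{(j)}$ belongs to $\mcH$.

Now let $B(f)=\delta(f)^2$. Theorem \ref{thm2} gives the first limit with $c_1=c(B)$. If $c_1=0$, then $c(\mcR^nB)=0$ for all $n$, so $\delta(\varphi^{(j)}_w)=0$ for all $j$ and $w$. By continuity, each $\varphi^{(j)}$ then satisfies (H1), and is constant by Proposition \ref{free}. This contradicts $\sum_j\E(\varphi^{(j)})=1$.

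For the second limit, put $B_m=r^{-m}\mathcal D_m$, which is bounded by (F1). Let $E_m(f)$ be the sum of $r^{-m}\E(f_w)$ over the cells of level $m$ that meet $\partial_0K$. If two cells of level $n+m$ intersect and lie in different cells of level $n$, then each meets the boundary of the cell of level $n$ containing it. Hence
\[
0\le B_{n+m}-\mcR^nB_m\le C\mcR^nE_m .
\]
By Theorem \ref{thm2}, for every $m$,
\[
c(B_m)\E(f)\le\liminf_nB_n(f)\le\limsup_nB_n(f)\le\big(c(B_m)+Cc(E_m)\big)\E(f).
\]
Lemma \ref{bdry} and dominated convergence give $c(E_m)\to0$. So $B_n(f)\to c_2\E(f)$ with $c_2=\sup_mc(B_m)$. Finally, $c_2>0$, because a nonconstant $\varphi^{(j)}$ has $\mathcal D_m(\varphi^{(j)})>0$ for some $m$.
\end{proof}

\end{document}
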